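# The extended Euclidean algorithm in nearly logarithmic depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field, subresultants, Toeplitz and Hankel determinants, and the complete extended Euclidean scheme can be computed in polynomial size and depth $O(\log n\log\log n)$. The previous bound, $O(\log^2 n)$, dates from the early 1980s, and depth $\Omega(\log n)$ is necessary. It follows that these determinants have formulas of size $n^{O(\log\log n)}$, and that Reed–Solomon codes over fields of polynomial size can be decoded by Boolean circuits of depth $O(\log n\log\log n)$.

## 1. Introduction

The *extended Euclidean scheme* of two polynomials is the list of all remainders, quotients and Bézout cofactors produced by Euclid's algorithm. It is governed by the subresultants, which are structured determinants. Does it need as much parallel time as we currently spend on a general determinant?

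A *circuit* over a field $\mathbb F$ has gates $+,\times$ of fan-in two, may use constants from $\mathbb F$, and computes formal polynomials. An *arithmetic network* [vzG86] may also use divisions, zero tests, Boolean gates and selections, all of bounded fan-in. These are needed for discontinuous outputs such as the Euclidean scheme. Both models are nonuniform here. Logarithms are to base 2.

### Previous results

- General determinants have polynomial-size circuits of depth $O(\log^2 n)$, and hence formulas of size $n^{O(\log n)}$ (Csanky [Cs76], Borodin–von zur Gathen–Hopcroft [BGH82], Berkowitz [Be84]).
- Von zur Gathen [vzG84] obtained depth $O(\log^2n)$ for the extended Euclidean scheme. Later structured-matrix algorithms reduced the number of processors [Pa92, BP94].
- Andrews and Wigderson [AW24] computed the gcd, the resultant and the final Bézout cofactors in constant depth with unbounded fan-in, hence in depth $O(\log n)$, in zero or large characteristic. They left the complete scheme open.
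- Ferman [Fe26] proved that in characteristic zero the complete scheme and the Hankel determinant have no polynomial-size constant-depth circuits. He reports that Andrews and Wigderson obtained the same main result independently.

To my knowledge, depth $O(\log^2 n)$ has remained the best upper bound for the complete scheme, for general subresultants, and for Toeplitz and Hankel determinants. For these determinants the best formula size has remained $n^{O(\log n)}$.

### New results

**Theorem 1.** Let $\mathbb F$ be any field, and let $T=(A_{i-j})_{0\le i,j<n}$, where the $A_k$ are $r\times r$ matrices of indeterminates. Put $N=2nr+2$. The coefficients of $\det(I+tT)$, and in particular $\det T$, have a circuit of size $N^{O(1)}$ and depth
$$O\big(\log N\,(\log\log N+\log r)\big).$$
The implied constants are absolute.

**Theorem 2.** For matrices of order $n$ and polynomials of degree at most $n$, the following can be computed in size $n^{O(1)}$ and depth $O(\log n\log\log n)$.

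1. By circuits over any field: determinants and adjugates of Toeplitz and Hankel matrices, and all coefficients of all subresultants and their cofactors. These polynomials therefore have formulas of size $n^{O(\log\log n)}$.
2. By arithmetic networks over any field: the complete extended Euclidean scheme, Padé approximants, and solutions of nonsingular Toeplitz systems.
3. By Boolean circuits of fan-in two, for $q\le n^{O(1)}$: the extended Euclidean scheme over $\mathbb F_q$, and the decoding of a Reed–Solomon code of length $n$ and dimension $k$ over $\mathbb F_q$ from up to $(n-k)/2$ errors.

The Toeplitz determinant and the Euclidean scheme have outputs that depend on $\Omega(n)$ inputs, so they require depth $\Omega(\log n)$. Their parallel complexity is therefore $(\log n)^{1+o(1)}$. I do not decide whether the factor $\log\log n$ can be removed. The exponent in the size bound is large and has not been optimized.

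### Method

We work by evaluation and interpolation, which in matrix form resembles the device by which D'Andrea, Hong, Krick and Szanto [DHKS07] prove Sylvester's formulas for subresultants. They multiply the Sylvester blocks by rectangular Vandermonde matrices. If $M_f$ is the matrix of multiplication by $f$ and $V,V'$ are Vandermonde matrices of suitable heights on nodes $\gamma$, then
$$M_fV=V'\operatorname{diag}(f(\gamma)).$$
In Vandermonde coordinates, polynomial multiplication thus takes constant depth. Truncation, however, takes a full interpolation, of depth $\log n$. Newton's iteration needs $\log n$ successive truncations, which gives $\log^2 n$.

We use a separate Vandermonde matrix for each group of *digits of the exponent*. Multiplication remains diagonal, and an approximate truncation, which reads only the leading digit, now takes constant depth. We arrange approximate truncations in a pipeline of length $O(\log n)$ whose final result is exact. The $h$-th group has $O(2^h)$ bits and must be updated only about once every $2^h$ steps. Each of the $O(\log\log n)$ groups therefore contributes depth $O(\log n)$.

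Several ingredients are classical: Newton iteration in an auxiliary variable [Pa92], the passage from finite Toeplitz matrices to a Wiener–Hopf problem of doubled block size, and delayed carries. The dyadic schedule is in the spirit of the tape simulations of Hennie–Stearns [HS66] and Pippenger–Fischer [PF79].

## 2. Bookkeeping

A *wide circuit* has two kinds of gates: products of two arguments, and linear combinations, with constant coefficients, of any number of arguments. A gate of fan-in $f$ costs $1+\log f$. The *size* of the circuit is its number of wires. Its *length* is the largest number of gates on a path, and its *cost* is the largest total cost of a path.

Fix $N\ge4$ and $1\le\rho\le N$. Call a wide circuit **shallow** if it has
$$\text{size }N^{O(1)},\qquad \text{length }O(\log N),\qquad\text{cost }O(\Delta),$$
where $\Delta=\log N\,(\log\log N+\log\rho)$. Shallow circuits are closed under a bounded number of compositions and under running $N^{O(1)}$ of them in parallel.

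We will need $N^{O(1)}$ distinct evaluation points. Let $\mathbb K=\mathbb F$ if $\mathbb F$ is large enough. Otherwise let $\mathbb K$ be a sufficiently large extension of $\mathbb F$ with $N^{O(1)}$ elements. In both cases $\delta=[\mathbb K:\mathbb F]=O(\log N)$.

**Lemma 3.** A shallow circuit over $\mathbb K$ whose outputs have coefficients in $\mathbb F$ can be converted to a circuit over $\mathbb F$ of size $N^{O(1)}$ and depth $O(\Delta)$. If $|\mathbb K|\le N^{O(1)}$, it can also be evaluated by a Boolean circuit with these bounds.

*Proof.* Use coordinates in an $\mathbb F$-basis of $\mathbb K$ containing $1$. A coordinate of a linear combination of $f$ arguments is a linear combination of $f\delta$ coordinates. A coordinate of a product is a linear combination of $\delta^2$ products of coordinates. So a gate of fan-in $f$ takes depth $O(1+\log f+\log\delta)$, and every path has $O(\log N)$ gates.

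In the Boolean case use coordinates over the prime field $\mathbb F_p$. The standard circuits for integer multiplication, iterated addition and reduction modulo the fixed $p$ evaluate a gate in depth $O(\log f+\log\log N)$. Summing along a path gives the claim. ∎

**Lemma 4.** Consider matrices of order at most $\rho$ whose entries are Laurent polynomials in at most two variables, with exponents bounded by $N^{O(1)}$, given by their coefficients. The following have shallow circuits:

1. the product of $N^{O(1)}$ such matrices;
2. the inverse modulo $t^N$ of a matrix polynomial congruent to $I$ modulo $t$;
3. the determinant.

*Proof.* For (1), evaluate at $N^{O(1)}$ points, multiply along a balanced binary tree, and interpolate. The length is $O(\log N)$ and the cost is $O(\log N\log 2\rho)$. The same bounds hold for matrices of order $\rho^{O(1)}$.

For (2), use $(I-F)^{-1}\equiv\sum_{k<N}F^k$ and (1).

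For (3), a determinant of order $\rho$ is an entry of a product of $\rho^{O(1)}$ matrices of order $\rho^{O(1)}$ whose entries are affine in the original entries [Be84, MV97]. Apply (1). ∎

## 3. Reduction to a factorization problem

Sections 4–6 prove the following statement.

**Proposition 5.** Let $N\ge4$ be a power of two and let $\rho\le N$. Let
$$G=I+tB(z),\qquad B(z)=\sum_{|s|\le N}B_sz^s,$$
where the $B_s$ are $\rho\times\rho$ matrices of indeterminates. A shallow circuit computes the coefficients of a matrix $\mathcal Y$, polynomial in $t$ and $z$, of degree less than $N$ in $t$ and at most $N^2$ in $z$, such that

- $\mathcal Y\equiv I \pmod t$, and
- $G\mathcal Y \bmod t^N$ contains no positive power of $z$.

*Proof of Theorem 1 from Proposition 5.* Round $N$ up to a power of two, take $\rho=2r$, and work modulo $t^N$. Put $A(z)=\sum_{|k|<n}A_kz^k$ and $T_m=(A_{i-j})_{0\le i,j<m}$. For $1\le m\le n$ define
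$$P=\begin{pmatrix}I_r&-z^mI_r\end{pmatrix},\qquad Q=\begin{pmatrix}I_r\\ z^{-m}I_r\end{pmatrix},\qquad J=\begin{pmatrix}I_r\\0\end{pmatrix}.$$
Write $[p]_+$ for the part of $p$ with nonnegative exponents of $z$, and $[p]_{[0,m)}$ for the part with exponents in $[0,m)$. Then
$$P[Qp]_+=[p]_+-z^m[z^{-m}p]_+=[p]_{[0,m)}.\tag{1}$$

Apply Proposition 5 with $B=QAP$, whose exponents have absolute value less than $2n\le N$. The matrix $M=[G\mathcal Y]_+$ is independent of $z$ and congruent to $I$ modulo $t$. Put $W=\mathcal YM^{-1}J$. Then $W$ has no negative powers of $z$, and $[GW]_+=J$. That is,
$$W+t[QAPW]_+=J.$$
Multiply by $P$ and put $x=PW$. By (1),
$$x+t[Ax]_{[0,m)}=I_r.$$
Thus $x=\sum_{0\le i<m}x_iz^i$, and $x_0,\dots,x_{m-1}$ form the first block column of $(I+tT_m)^{-1}$.

Deleting the first block row and column of $T_m$ leaves $T_{m-1}$. Jacobi's complementary minor identity therefore gives
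$$\det x_0=\frac{\det(I+tT_{m-1})}{\det(I+tT_m)},$$
where the empty determinant is $1$.

Compute these $n$ series in parallel, multiply them, and invert the product. The result is $\det(I+tT_n)$ modulo $t^N$, and this polynomial has degree at most $nr<N$. By Lemma 4 the whole computation is shallow. Lemma 3 finishes the proof. ∎

## 4. Digits and carries

Let $L=2^H$ be the least power of two with $L\ge4\log N$. Then $L=O(\log N)$ and $H=O(\log\log N)$. Put
$$\sigma_j=N2^{-\lfloor j/2\rfloor},\qquad \varepsilon_j=(-1)^j\qquad(0\le j\le L).$$
Note that $\sigma_L\le1/N$.

### The grid

The computation takes place on the *cells* $c=(i,j)$ with $0\le i,j<L$. Directed edges go from $(i,j)$ to $(i+1,j)$ and to $(i,j+1)$.

For $0\le h\le H$, partition the grid into aligned squares of side $2^h$, called *$h$-blocks*. The corner of the $h$-block containing $c$ is
$$c_h=\big(2^h\lfloor i/2^h\rfloor,\ 2^h\lfloor j/2^h\rfloor\big).$$
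The *height* of an edge is the least $k$ such that both endpoints lie in the same $k$-block. Thus $1\le k\le H$.

### Place values

A cell $c=(i,j)$ has two scales, $S_t(c)=2^i$ and $S_z(c)=\sigma_j2^i$. Define
$$\alpha_h(c)=2^{-16\cdot2^h}S_t(c_h),\qquad \beta_h(c)=2^{-16\cdot2^h}S_z(c_h)\qquad(0\le h\le H).$$
These numbers depend only on the $h$-block of $c$.

Let $(w,S)$ be either $(\alpha,S_t)$ or $(\beta,S_z)$. Then $w_0(c)=2^{-16}S(c)$, and for $1\le h\le H$:
$$w_{h-1}(c)/w_h(c)\ \text{ is an integer between }2\text{ and }2^{9\cdot2^h},\tag{2}$$
$$w_{h-1}(c)\le2^{-7\cdot2^h}S(c).\tag{3}$$
Indeed, decreasing each coordinate of a cell by at most $k$ multiplies $S$ by a power of two in $[2^{-k},2^k]$. Apply this with $k=2^{h-1}$ to the pairs $(c_{h-1},c_h)$ and $(c,c_{h-1})$.

### Monomials and their weights

Let $R$ be the polynomial ring over $\mathbb K$ in the entries of the $B_s$, and let
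$$\Lambda=R[u_0^{\pm1},v_0^{\pm1},u_1,v_1,\dots,u_H,v_H].$$
A *monomial* always means a monomial $\mu=\prod_hu_h^{a_h}v_h^{b_h}$ in these new variables. The monomials of a matrix are those that occur in some entry. The *weight* of $\mu$ at the cell $c$ is
$$(d,s)=\Big(\sum_ha_h\alpha_h(c),\ \sum_hb_h\beta_h(c)\Big).$$
The rule $\mu\mapsto t^dz^s$ defines an $R$-algebra homomorphism $\pi_c$ into the ring of Laurent polynomials with rational exponents. All weights that occur in the algorithm will be integers. We regard the $a_h$ and $b_h$ as digits of $d$ and $s$, with $a_0$ and $b_0$ the most significant.

### Carry maps

An edge $c\to c'$ of height $k$ has an $R$-linear *carry map* $\Lambda\to\Lambda$, which sends monomials to monomials. It leaves $a_h$ unchanged for $h>k$. It replaces $a_0,\dots,a_k$ by the unique integers $a_0',\dots,a'_k$ with
$$\sum_{h\le k}a'_h\alpha_h(c')=\sum_{h\le k}a_h\alpha_h(c),\qquad 0\le a'_h<\frac{\alpha_{h-1}(c')}{\alpha_h(c')}\quad(1\le h\le k).\tag{4}$$
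This mixed-radix expansion exists by (2), because the right side is an integer multiple of $\alpha_k(c)=\alpha_k(c')$. The digits $b_h$ are treated in the same way, using $\beta$.

The place values of index greater than $k$ agree at $c$ and $c'$. Hence **carry maps preserve weights**: carrying and then applying $\pi_{c'}$ is the same as applying $\pi_c$.

## 5. The factorization algorithm

For fixed $j$, the cells $(0,j),\dots,(L-1,j)$ perform a Newton iteration in which the $t$-adic precision doubles at each step. The iteration splits off a factor containing only nonnegative, or only nonpositive, powers of $z$. It passes to iteration $j+1$ a matrix whose terms $t^dz^s$ have a narrower range of slopes $s/d$. That matrix is passed on in increments, so the next iteration can start at once.

### One cell

Cell $c=(i,j)$ receives four $\rho\times\rho$ matrices $X,Y,E,D$ over $\Lambda$. Put $m=2^i$. The cell forms
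$$U=E+XDY$$
and splits it, monomial by monomial, as $U=U_1+U_2+U_3$. The split uses only the leading digits. For a monomial, put $\hat d=a_0\alpha_0(c)$ and $\hat s=b_0\beta_0(c)$. Its term goes to

- $U_3$ if $\hat d\ge2m$;
- $U_2$ if $\hat d<2m$ and $\varepsilon_j\hat s\ge\sigma_jm/4$;
- $U_1$ otherwise.

The outputs of the cell are
$$\begin{aligned}
D'&=-U_1X,\qquad X'=X+D',\qquad Y'=Y-YU_2,\\
E'&=U_3-U_1U-UU_2+U_1U_2+U_1UU_2 .
\end{aligned}\tag{5}$$
Direct expansion shows that
$$(I-U_1)(I+U)(I-U_2)=I+E'.\tag{6}$$

The matrices $X',Y',E'$ are sent to $(i+1,j)$, and $D'$ is sent to $(i,j+1)$, whenever these cells exist. Each passes through the carry map of its edge and becomes the corresponding unprimed input.

### Boundary inputs

For $i=0$, take $X=Y=I$ and $E=0$. For $j=0$ and $i>0$, take $D=0$.

At $(0,0)$, take $D=\sum_sB_s\mu_s$. Here $\mu_s$ is the monomial of weight $(1,s)$ whose digits of index $h\ge1$ all lie in the reduced ranges of (4). It exists because $\alpha_H=2^{-16L}$ and $\beta_H=N2^{-16L}$ are reciprocals of integers. Thus $\pi_{(0,0)}(D)=tB$.

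### The leading digits are accurate

**Lemma 6.** At cell $c=(i,j)$, every monomial of every matrix named above satisfies
$$0\le a_h,b_h\le2^{13\cdot2^h}\qquad(1\le h\le H),$$
$$0\le d-\hat d\le m/4,\qquad 0\le s-\hat s\le\sigma_jm/4.$$

*Proof.* A monomial of $U$, and hence of $U_1$, $U_2$ or $U_3$, is a product of at most three input monomials of the cell. By (5), every monomial in the cell is a product of at most nine.

Fix $h\ge1$ and an $(h-1)$-block. The ratio $\theta=\alpha_{h-1}/\alpha_h$ is constant on this block. An edge entering the block has height at least $h$, so the monomials it delivers have $0\le a_h<\theta$. The same holds for the boundary inputs. An edge inside the block has height less than $h$ and does not change $a_h$.

By induction, $a_h\le9^{p+q+1}\theta$ at the cell with offset $(p,q)$ from the corner of the block. Since $p+q+1<2^h$, we have $a_h\le2^{4\cdot2^h}\theta$. Now (2) gives $a_h\le2^{13\cdot2^h}$, and (3) gives
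$$0\le d-\hat d=\sum_{h\ge1}a_h\alpha_h(c)\le\sum_{h\ge1}2^{4\cdot2^h}\alpha_{h-1}(c)\le S_t(c)\sum_{h\ge1}2^{-3\cdot2^h}\le\frac{S_t(c)}4 .$$
The argument for $b_h$ and $s$ is identical, with $\beta$ and $S_z$. ∎

### Supports

Define
$$\begin{aligned}
C_0&=\{(d,s)\in\mathbb Z^2:|s|\le Nd\},\\
C_{j+1}&=C_j\cap\{\varepsilon_js\le\sigma_jd/2\},\\
C_j^*&=C_j\cap\{\varepsilon_js\ge0\}.
\end{aligned}$$
These sets contain $(0,0)$ and are closed under addition. By induction, $C_j=\{(d,s)\in\mathbb Z^2:|s|\le\sigma_jd\}$ for even $j$. Consequently $|s|\le\sigma_jd$ on $C_j$ for every $j$.

**Lemma 7.** At cell $(i,j)$, with $m=2^i$, the weight $(d,s)$ of every monomial satisfies the following conditions.

| Matrix | Range of $d$ | Set containing $(d,s)$ |
|---|---|---|
| $X$ | $[0,3m]$ | $C_{j+1}$ |
| $Y$ | $[0,3m]$ | $C_j^*$ |
| $D$ | $[m,6m]$ | $C_j$ |
| $E,\ U$ | $[m,12m]$ | $C_j$ |
| $U_1$ | $[m,3m]$ | $C_{j+1}$ |
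| $U_2$ | $[m,3m]$ | $C_j^*$ |
| $U_3$ | $[2m,12m]$ | $C_j$ |
| $X'$ | $[0,6m]$ | $C_{j+1}$ |
| $Y'$ | $[0,6m]$ | $C_j^*$ |
| $D'$ | $[m,6m]$ | $C_{j+1}$ |
| $E'$ | $[2m,18m]$ | $C_j$ |

These are statements about monomials in $\Lambda$. They do not rely on any cancellation under $\pi_c$.

*Proof.* We use induction on $i+j$. The boundary inputs satisfy the table. Suppose that $X,Y,D,E$ do. Weights add under multiplication, so $U=E+XDY$ does too.

Apply Lemma 6 to the splitting rule.

- A monomial of $U_3$ has $d\ge\hat d\ge2m$.
- A monomial of $U_1$ or $U_2$ has $d<2m+m/4\le3m$.
- A monomial of $U_2$ has $\varepsilon_js\ge\varepsilon_j\hat s-\sigma_jm/4\ge0$.
- A monomial of $U_1$ has $\varepsilon_js\le\varepsilon_j\hat s+\sigma_jm/4<\sigma_jm/2\le\sigma_jd/2$.

This proves the rows for $U_1,U_2,U_3$. The four output rows follow term by term from (5).

Finally, carry maps preserve weights. The bounds on $X',Y',E'$ imply the input conditions at $(i+1,j)$, where $m$ is doubled. The bound on $D'$ is the input condition at $(i,j+1)$. ∎

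### The result is exact

Use a bar for the image of a matrix under the map $\pi_c$ of its own cell, and subscripts for the cell. By Lemma 7, barred matrices have entries in $R[t,z^{\pm1}]$. A barred output equals the barred input that it becomes at the next cell.

Put $G_0=G$, and for $0\le j<L$ put
$$G_{j+1}=\overline{X'}_{L-1,j},\qquad Y_j=\overline{Y'}_{L-1,j}.$$
All these matrices are congruent to $I$ modulo $t$, because $\overline{U}_1$ and $\overline{U}_2$ are always divisible by $t$.

Since $X'=X+D'$, we have $G_{j+1}=I+\sum_i\overline{D'}_{i,j}$. Together with the boundary inputs, this gives
$$G_j=I+\sum_{i<L}\overline D_{i,j}\qquad(0\le j<L).$$

For fixed $j$ we claim that
$$\overline{X'}_{i,j}\Big(I+\sum_{k\le i}\overline D_{k,j}\Big)\overline{Y'}_{i,j}=I+\overline{E'}_{i,j}.\tag{7}$$
By the case $i-1$, or by the boundary conditions when $i=0$, the inputs of cell $(i,j)$ satisfy
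$$\overline X\Big(I+\sum_{k<i}\overline D_{k,j}\Big)\overline Y=I+\overline E.$$
Add $\overline X\,\overline D\,\overline Y$ to both sides, so that the right side becomes $I+\overline U$. Multiply on the left by $I-\overline U_1$ and on the right by $I-\overline U_2$. Then (6) gives (7).

At $i=L-1$, Lemma 7 shows that $\overline{E'}$ is divisible by $t^{2^L}$, hence by $t^N$. Therefore
$$G_{j+1}G_jY_j\equiv I\pmod{t^N}\qquad(0\le j<L).$$
All three factors are invertible modulo $t^N$. Two consecutive relations give
$$G_jY_j\equiv G_{j+1}^{-1}\equiv Y_{j+1}G_{j+2}.$$
Applying this for $j=0,2,\dots,L-2$ yields
$$G\cdot Y_0Y_2\cdots Y_{L-2}\equiv Y_1Y_3\cdots Y_{L-1}\cdot G_L\pmod{t^N}.\tag{8}$$

By Lemma 7, the even-indexed $Y_j$ contain only nonnegative powers of $z$, and the odd-indexed ones only nonpositive powers. The exponents $(d,s)$ of $G_L$ lie in $C_L$, so they are integers with $|s|\le d/N$. Hence $G_L\bmod t^N$ does not involve $z$.

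The right side of (8) thus has no positive power of $z$ modulo $t^N$, and
$$\mathcal Y=Y_0Y_2\cdots Y_{L-2}\bmod t^N\tag{9}$$
has the properties required in Proposition 5. Its degree in $z$ is at most $N^2$, because its exponents lie in $C_0$.

## 6. Running the algorithm in Vandermonde coordinates

It remains to compute (9) by a shallow circuit.

By Lemma 7, the weights in a cell satisfy $0\le d\le18m$ and $|s|\le18\sigma_jm$. Lemma 6 then gives $|a_0|,|b_0|\le19\cdot2^{16}<2^{21}$. So all monomials of the matrices in the table satisfy
$$|a_h|,|b_h|\le e_h:=2^{21\cdot2^h}\qquad(0\le h\le H).\tag{10}$$

Choose $\Gamma_h\subset\mathbb K^\times$ with $|\Gamma_h|=2e_h+1\le2^{23\cdot2^h}$. The matrix
$$V_h=(\gamma^a)_{\gamma\in\Gamma_h,\ |a|\le e_h}$$
is a Vandermonde matrix with rescaled rows, so it is invertible.

We represent an element of $\Lambda$ by its values at all points of $\Omega=\prod_{h=0}^H\Gamma_h^2$, where $(u_h,v_h)$ ranges over $\Gamma_h^2$. We have
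$$\prod_{h\le k}|\Gamma_h|^2\le2^{92\cdot2^k},\qquad\text{and so}\qquad|\Omega|\le2^{92L}=N^{O(1)}.$$

Call an $R$-linear map $\Phi:\Lambda\to\Lambda$ *$k$-local* if it has the form $\Phi(\mu\nu)=\varphi(\mu)\nu$. Here $\mu$ ranges over monomials in the variables of index at most $k$, $\nu$ ranges over monomials in the remaining variables, and $\varphi(\mu)$ is zero or a monomial in the variables of index at most $k$.

The three maps $U\mapsto U_1,U_2,U_3$ are $0$-local. The carry map of an edge of height $k$ is $k$-local.

**Lemma 8.** Let $\Phi$ be $k$-local, and let $p\in\Lambda$ have all its monomials in the range (10). Each value of $\Phi(p)$ on $\Omega$ is a linear combination of at most $2^{92\cdot2^k}$ values of $p$ on $\Omega$. The coefficients lie in $\mathbb K$ and do not depend on $p$.

*Proof.* Specialize the variables of index greater than $k$ to their values at the point in question. This specialization commutes with $\Phi$. The coefficients of the specialized $p$ are obtained from its values on $\prod_{h\le k}\Gamma_h^2$ by the matrix $\bigotimes_{h\le k}(V_h^{-1}\otimes V_h^{-1})$. Applying $\varphi$ and evaluating is a fixed $\mathbb K$-linear function of these coefficients. The composite is a single linear combination of the stated values. ∎

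The wide circuit consists of four parts.

1. **Input.** Each value of an entry of the initial $D$ is a linear combination of $2N+1$ inputs.
2. **Cells.** Matrix sums and products are computed separately at each point of $\Omega$. The split of $U$ uses Lemma 8 with $k=0$, so it has bounded fan-in. A cell has length $O(1)$ and cost $O(\log2\rho)$.
3. **Edges.** By Lemma 8, an edge of height $k$ has length $1$ and cost $O(2^k)$.
4. **Output.** By full interpolation, each coefficient of an entry of $Y_j\bmod t^N$ is a linear combination of at most $|\Omega|$ values at cell $(L-1,j)$. The product (9) is then computed by Lemma 4.

The size is $N^{O(1)}$, and parts 1 and 4 are shallow.

A path through parts 2 and 3 follows a directed path in the grid. It visits fewer than $2L$ cells, so its length is $O(L)$. An edge of height $k$ raises one coordinate to a positive multiple of $2^{k-1}$. Coordinates never decrease, so the path uses at most $2L/2^{k-1}$ edges of height $k$. Its cost is therefore at most
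$$O(L\log2\rho)+\sum_{k=1}^H\frac{2L}{2^{k-1}}\cdot O(2^k)=O\big(L(\log2\rho+H)\big)=O(\Delta).$$
The circuit is shallow. This proves Proposition 5, and with it Theorem 1. ∎

## 7. Applications

### Matrices made of Toeplitz strips

**Lemma 9.** Let $M$ be an $n\times n$ matrix consisting of $r$ horizontal Toeplitz strips, possibly with one column replaced by an arbitrary column. Then $\det M$ is the determinant of a block Toeplitz matrix with $n\times n$ blocks, each of order at most $r+4$. The entries of this matrix are computable from those of $M$ in constant depth.

*Proof.* We use the displacement representation of Kailath, Kung and Morf [KKM79]. Let $Z$ be the lower shift matrix. The matrix $M-ZMZ^{\mathsf T}$ vanishes outside the first rows of the strips, the first column, the replaced column and the column after it. Hence
$$M-ZMZ^{\mathsf T}=\sum_{k=1}^{\ell}p_kq_k^{\mathsf T},\qquad \ell\le r+3,$$
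with vectors $p_k,q_k$ that can be read off directly.

Let $P_k$ and $Q_k$ be the lower triangular Toeplitz matrices with first columns $p_k$ and $q_k$. Telescoping gives
$$M=\sum_{a<n}Z^a(M-ZMZ^{\mathsf T})(Z^{\mathsf T})^a=\sum_kP_kQ_k^{\mathsf T}.$$
By the Schur complement formula,
$$\det M=\det\begin{pmatrix}0&-P_1&\cdots&-P_\ell\\ Q_1^{\mathsf T}&I&&\\ \vdots&&\ddots&\\ Q_\ell^{\mathsf T}&&&I\end{pmatrix}.$$
Every displayed block is Toeplitz. Interchanging the inner and outer indices, in both rows and columns, gives a block Toeplitz matrix with blocks of order $\ell+1$. ∎

### Proof of Theorem 2

**Part 1.** An entry of the adjugate of a Toeplitz matrix is the determinant obtained by replacing one column with a unit vector. Reversing the columns of a Hankel matrix makes it Toeplitz. Lemma 9 and Theorem 1 cover these cases.

Let $\deg f=n\ge\deg g=n'>d\ge0$. The subresultant $\operatorname{Sres}_d(f,g)$ is the determinant of a matrix of order $n+n'-2d$ with two Toeplitz strips, whose last column is replaced by
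$$(x^{n'-d-1}f,\dots,f,\ x^{n-d-1}g,\dots,g)^{\mathsf T}$$
(see [DHKS07, equation (1)]). Expansion along this column gives $\operatorname{Sres}_d=\xi_df+\eta_dg$, which defines the cofactors $\xi_d,\eta_d$.

By linearity in the last column, each coefficient of $\operatorname{Sres}_d$, $\xi_d$ or $\eta_d$ is a determinant covered by Lemma 9 with $r=2$. Unfolding a circuit of depth $O(\log n\log\log n)$ gives a formula of size $n^{O(\log\log n)}$.

**Part 2.** Toeplitz systems follow from part 1 by Cramer's rule.

For the Euclidean scheme, treat all possible pairs of input degrees in parallel and select the right pair by zero tests. So assume $\deg f=n\ge\deg g=n'$. Put $r_0=f$, $r_1=g$ and $r_{k+1}=r_{k-1}-q_kr_k$. Let $\tau_d$ be the coefficient of $x^d$ in $\operatorname{Sres}_d$.

We use the fundamental theorem of subresultants [GG13, §6.10]: for $0\le d<n'$, a remainder of degree $d$ occurs if and only if $\tau_d\ne0$. In that case $(\operatorname{Sres}_d,\xi_d,\eta_d)/\tau_d$ consists of that remainder and its two Bézout cofactors, all divided by the leading coefficient of the remainder.

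Part 1, one round of zero tests and one round of divisions therefore give all the monic remainders $\tilde r_k$ with their cofactors. Counting the nonzero $\tau_d$ and selecting puts them in consecutive positions, in depth $O(\log n)$.

Next perform all the divisions
$$\tilde r_{k-1}=\tilde q_k\tilde r_k+\lambda_{k+1}\tilde r_{k+1}$$
in parallel, where the last division is exact. For given degrees, division by a monic polynomial reduces, by reversing coefficients, to one power series inversion and two multiplications. Lemmas 3 and 4 apply to these. We again treat all pairs of degrees in parallel and select.

The leading coefficients $\kappa_k$ of the $r_k$ satisfy $\kappa_{k+1}=\kappa_{k-1}\lambda_{k+1}$. So each is a product of $O(n)$ known scalars. Finally $r_k=\kappa_k\tilde r_k$ and $q_k=(\kappa_{k-1}/\kappa_k)\tilde q_k$, and the cofactors are multiplied by $\kappa_k$. This gives the complete scheme.

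A Padé approximant to $g$ modulo $x^n$, when it exists, is read from one row of the scheme of $(x^n,g)$ [GG13, §5.9].

**Part 3.** The network in part 2 has a bounded number of stages. Each stage is a shallow circuit, a round of divisions or zero tests, or a counting and selection step. Over $\mathbb F_q$, Lemma 3 handles the shallow stages. Divisions and zero tests can be done by table lookup, in size $q^{O(1)}$ and depth $O(\log q)$. Counting and selection have Boolean depth $O(\log n)$.

For decoding we use Gao's theorem [Ga03]. Let $f=\prod_i(x-\gamma_i)$, the product over the evaluation points, and let $g$ interpolate the received word. Let $r=\xi f+\eta g$ be the first remainder of degree less than $(n+k)/2$, where the final zero remainder is allowed. If there are at most $(n-k)/2$ errors, the message polynomial is $r/\eta$.

The decoder therefore consists of one fixed linear map, the Euclidean scheme, a selection and one polynomial division. ∎

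### Two further consequences

Chaugule et al. [CKL+23] showed that certain Schur polynomials with many distinct part sizes have no polynomial-size formulas unless the determinant does. Our bound applies at the other end of the range.

**Corollary 10.** If $|\lambda|\le n$ and $\lambda$ has $r\ge1$ distinct part sizes, then over every field the Schur polynomial $s_\lambda(x_1,\dots,x_n)$ has formulas of size $n^{O(\log r+\log\log n)}$.

*Proof.* The Jacobi–Trudi matrix $(h_{\lambda_i-i+j})$ consists of $r$ Toeplitz strips. Its entries are coefficients of $\prod_i(1-x_it)^{-1}$, which Lemma 4 computes. Apply Lemma 9, Theorem 1 and Lemma 3, and unfold the circuit. ∎

Finally, Theorem 2 constrains possible hardness results. If the general determinant were an affine projection of a Hankel determinant or subresultant of polynomial order, then it too would have formulas of size $n^{O(\log\log n)}$.

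## References

- [AW24] R. Andrews, A. Wigderson. Constant-depth arithmetic circuits for linear algebra problems. FOCS 2024; arXiv:2404.10839.
- [Be84] S. Berkowitz. On computing the determinant in small parallel time using a small number of processors. *Inform. Process. Lett.* 18 (1984).
- [BGH82] A. Borodin, J. von zur Gathen, J. Hopcroft. Fast parallel matrix and GCD computations. *Inform. and Control* 52 (1982).
- [BP94] D. Bini, V. Pan. *Polynomial and Matrix Computations*, Vol. 1. Birkhäuser, 1994.
- [CKL+23] P. Chaugule, M. Kumar, N. Limaye, C. K. Mohapatra, A. She, S. Srinivasan. Schur polynomials do not have small formulas if the determinant does not. *Comput. Complexity* 32 (2023); arXiv:1911.12520.
- [Cs76] L. Csanky. Fast parallel matrix inversion algorithms. *SIAM J. Comput.* 5 (1976).
- [DHKS07] C. D'Andrea, H. Hong, T. Krick, A. Szanto. An elementary proof of Sylvester's double sums for subresultants. *J. Symbolic Comput.* 42 (2007).
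- [Fe26] A. Ferman. The complete extended Euclidean scheme is not in piecewise arithmetic AC⁰. arXiv:2608.01987 (2026).
- [Ga03] S. Gao. A new algorithm for decoding Reed–Solomon codes. In *Communications, Information and Network Security*, Kluwer, 2003.
- [GG13] J. von zur Gathen, J. Gerhard. *Modern Computer Algebra*, 3rd ed. Cambridge University Press, 2013.
- [HS66] F. Hennie, R. Stearns. Two-tape simulation of multitape Turing machines. *J. ACM* 13 (1966).
- [KKM79] T. Kailath, S.-Y. Kung, M. Morf. Displacement ranks of matrices and linear equations. *J. Math. Anal. Appl.* 68 (1979).
- [MV97] M. Mahajan, V. Vinay. Determinant: combinatorics, algorithms, and complexity. *Chicago J. Theoret. Comput. Sci.* (1997).
- [Pa92] V. Pan. Parametrization of Newton's iteration for computations with structured matrices and applications. *Comput. Math. Appl.* 24 (1992).
- [PF79] N. Pippenger, M. Fischer. Relations among complexity measures. *J. ACM* 26 (1979).
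- [vzG84] J. von zur Gathen. Parallel algorithms for algebraic problems. *SIAM J. Comput.* 13 (1984).
- [vzG86] J. von zur Gathen. Parallel arithmetic computations: a survey. MFCS 1986, 93–112.
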